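\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\av}{\operatorname{av}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The gyroid as a global minimizer\\ in a ternary nonlocal model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the diffuse-interface model of $ABC$ triblock copolymers in three dimensions, with the standard triple-well potential. For an open set of compositions and interaction coefficients near the onset of microphase separation, we prove that the ground state is a gyroid. Its energy per unit volume is a lower bound on every flat torus, and only its congruent copies attain the bound. No symmetry is imposed on the competitors. The proof writes the energy as a sum of squares plus a small remainder, and classifies the patterns on which the squares vanish.
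\end{abstract}

\section{Introduction}

An $ABC$ triblock copolymer is a chain made of three chemically different blocks. Unlike monomers repel, but the bonds along the chain prevent separation on a large scale, and the melt settles into a microscopic pattern. Layers, core shell cylinders and arrays of spheres are all observed. The most intricate of the common patterns is the \emph{alternating gyroid}. Here the two end blocks fill interlocking labyrinths, and the middle block gathers on the surface between them; see \cite{mogi} and its interpretation in \cite{matsen}.

We use the density functional of Nakazawa and Ohta \cite{no}, in the form given by Alama, Bronsard, Lu and Wang \cite{ablw2} with constant factors absorbed into the coefficients. On an arbitrary flat three-dimensional torus $\TT$ it reads
\begin{equation}\label{energy}
\mathcal E(u)=\int_\TT\Big[\frac{\epsilon^2}{2}|\nabla u|^2+W(u)\Big]dx+\sum_{i,j=1}^2\frac{\gamma_{ij}}2\int_\TT\int_\TT G(x-y)u_i(x)u_j(y)\,dx\,dy .
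\end{equation}
Here $G$ is the mean zero Green's function of $-\Delta$, and
\[
W(u)=\sum_{i=0}^2u_i^2(1-u_i)^2 .
\]
A state $u=(u_1,u_2,u_0)\in H^1(\TT;\R^3)$ is admissible if $\sum_iu_i=1$ and each $u_i$ has a prescribed mean $M_i$. Phase $1$ is the middle block.

The model is isotropic, so both the lattice and the shape of a pattern must be selected by minimization. The basic problem, raised for core shell and double bubble assemblies in \cite{ablw2}, is to prove that the observed periodic patterns are global minimizers. We do this for the gyroid.

\subsection*{The gyroid ground state}

Define $g:\R^3\to\R$ by
\[
g(\sqrt2\,x)=\tfrac2{\sqrt3}\,(\sin x_1\cos x_2+\sin x_2\cos x_3+\sin x_3\cos x_1).
\]
Its zero set is the usual nodal model \cite{vsn} of Schoen's gyroid surface \cite{schoen}. Let $\Gamma$ be the group of isometries preserving $g$, which is the chiral space group $I4_132$.

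We next choose the parameters. For $t$ near $1$ put
\[
\nu=\frac{3-t^2}2,\qquad a=\frac{3t^2-8t+3}{\nu},\qquad b=\frac{2t}{\sqrt\nu},\qquad \rho=a+10,
\]
and fix $t\in(0.98,1)$ such that
\begin{equation}\label{tuning}
b^2=\frac{2(\rho-4)(\rho-3)^2}{\rho(\rho-4/3)} .
\end{equation}
Such a $t$ exists. At $t=0.98$ the left side is below $3.77$ and the right side is above $3.86$, while at $t=1$ they equal $4$ and $3.75$. Since $\rho$ decreases in $t$ and the right side increases in $\rho$, we have $8<\rho<8.08$ and $b^2<3.87$.

Let $M^*$ be the composition with $M_1^*=t/3$ and $M^*_0=M^*_2$. All three fractions are close to $1/3$. The value of $\epsilon$ only sets the unit of length, and we take $\epsilon^2=\nu/3$. We describe a state of mean $M$ by two functions $p,q$ of mean zero:
\[
u_1=M_1+\tfrac23\sqrt\nu\,q,\qquad u_2=M_2+\sqrt\nu\,\big(\tfrac p{\sqrt3}-\tfrac q3\big),\qquad u_0=M_0-\sqrt\nu\,\big(\tfrac p{\sqrt3}+\tfrac q3\big).
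\]
Let $\gamma^{\delta,h}$ be the positive definite matrix whose quadratic form in $(u_1-M_1,u_2-M_2)$ is
\[
\tfrac29\nu^2\big[(1-h)p^2+(36/\rho-\delta)q^2\big].
\]
At $M=M^*$ the uniform state loses stability as $h$ passes through $0$.

\begin{theorem}\label{main}
For every sufficiently small $\delta>0$ there is $h_0>0$ with the following property. Let $0<h<h_0$, and let $(M,\gamma)$ lie within distance $h^{3/2}$ of $(M^*,\gamma^{\delta,h})$. Then there is a smooth triply periodic state $u_*$ of mean $M$, with energy $e_*$ per unit volume, such that:
\begin{enumerate}
\item[(a)] $u_*(x/\kappa)$ is $\Gamma$-invariant for some $\kappa>0$. As $h\to0$ we have $\kappa\to1$ and $q_*=O(h)$, and $h^{-1/2}p_*(x/\kappa)$ converges in $C^\infty$ to a positive multiple of $g$.
\item[(b)] On every flat torus $\TT$, every admissible $u$ satisfies
\[
\mathcal E(u)\ge e_*|\TT| .
\]
Equality holds if and only if the periodic extension of $u$ is $u_*$ composed with an isometry of $\R^3$.
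\end{enumerate}
\end{theorem}

In particular, take a cubic torus whose side is any multiple of $2\sqrt2\pi/\kappa$. Its global minimizers are exactly the left-handed and right-handed copies of $u_*$ that fit on it. The surface $\{p_*=0\}$ is a gyroid separating a labyrinth rich in phase $2$ from one rich in phase $0$, and the middle block is in excess along it (Remark~\ref{shape}).

The admissible parameters form an open set in the five-dimensional space of all $(M,\gamma)$. We do not estimate its size. The theorem concerns weak segregation, and it does not cover the sharp-interface limit or the double gyroid of diblock melts.

\subsection*{Earlier work}

For ternary systems, lamellar local minimizers were found by Ren and Wei \cite{rw1}, and stationary assemblies of double bubbles and core shells were constructed in \cite{rw2,rwang}. Global minimizers have been described in a planar dilute limit \cite{ablw1,ablw2}. Xu and Du \cite{xd} showed that the optimal pattern depends strongly on the parameters even in one dimension, and they point out that a proof of periodicity is missing.

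For binary systems, periodicity in one dimension goes back to M\"uller \cite{muller}, and uniform distribution of energy in any dimension is due to Alberti, Choksi and Otto \cite{aco}. Reggiani \cite{reggiani} recently proved that lamellae are global minimizers of the balanced sharp-interface energy. The triangular lattice is now known to minimize the planar Coulomb renormalized energy \cite{openai}. Cristoferi \cite{cristoferi} constructed local minimizers near stable periodic surfaces of constant mean curvature. To our knowledge, no gyroid or other bicontinuous pattern has been shown to be a global minimizer of a copolymer energy on arbitrarily large domains.

The mechanism we use is known in physics. A second, noncritical component makes the quartic Landau coefficient depend on the angle between wave vectors \cite{mt}. Erukhimovich \cite{eru}, extending Leibler's theory \cite{leibler}, predicted the alternating gyroid in this way by comparing a list of symmetric candidates. Here we must exclude all competitors, including defective and nonperiodic arrangements on tori of any size.

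\subsection*{Outline of the proof}

Near onset, $p$ is approximately a multiple of a solution of $\Delta P=-P$. The quartic energy is then a weighted integral of the power spectrum of $P^2$. Condition \eqref{tuning} makes the weight, after subtraction of an exact sum rule, nonnegative with zeros only at squared frequencies $3$ and $4$. This use of a sharp multiplier is in the spirit of \cite{ce,reggiani}.

In Section 2 we show that lamellae and gyroids are essentially the only patterns whose squares have this spectrum. The parameter $\delta$ breaks the tie in favor of the gyroid. In Section 3 we write the full energy as a sum of squares plus a small remainder. In Section 4 we compare a minimizer locally with rigid copies of $u_*$, as is done in geometric rigidity and atomistic crystallization \cite{fjm,ft}, and show that the remainder cannot pay for any deviation.

\subsection*{On notation}

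We write $D=-i\nabla$, and we write radial Fourier multipliers as functions of $s=|D|^2=-\Delta$. The \emph{spectrum} of a bounded function is the support of its Fourier transform. The mean of a periodic function is denoted by $\av$. A \emph{copy} of a function is its composition with an isometry.

\section{The limiting geometric problem}

Let $\ZZ$ be the set of real solutions on $\R^3$ of
\begin{equation}\label{system}
(\Delta+1)P=0,\qquad B[P]:=(\Delta+3)(\Delta+4)(P^2-1)=0 .
\end{equation}
When the first equation holds,
\begin{equation}\label{Bpos}
B[P]=4|\nabla^2P|^2+6|\nabla P|^2+2P^2-12 .
\end{equation}
So the solutions are uniformly bounded, and $\ZZ$ is compact in $C^\infty_{\rm loc}$. Each $P\in\ZZ$ satisfies $P^2=1+F_3+F_4$, where $F_j$ is bounded and $\Delta F_j=-jF_j$.

There are two families of examples. The \emph{lamellae} $\sqrt2\cos(k\cdot x+\varphi)$, $|k|=1$, have $F_3=0$ and $\av F_4^2=\frac12$. The function $g$ has
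\begin{equation}\label{gsquare}
F_3(\sqrt2x)=\tfrac43\sum_{\rm cyc}\sin x_1\sin2x_2\cos x_3,\qquad F_4(\sqrt2x)=-\tfrac13\sum_{\rm cyc}\cos2x_1\cos2x_2,
\end{equation}
so that $\av F_3^2=\frac23$ and $\av F_4^2=\frac1{12}$.

\subsection{Lamellae and gyroids}

\begin{lemma}\label{finite}
Let $P\in\ZZ$, and suppose that distinct points of its spectrum $\Sigma$ are at distance at least $1$. Then $P$ is a lamella or a copy of $g$.
\end{lemma}

\begin{proof}
We have $P=\sum_{k\in\Sigma}a_ke^{ik\cdot x}$, where $a_k\ne0$, $\av P^2=1$, and $\Sigma=-\Sigma$ is a finite set of unit vectors. If $\Sigma$ has two points, $P$ is a lamella. Otherwise let $K$ be its convex hull, regarded as its own face if it is planar.

Suppose that $k,k'$ span an edge of $K$, or a chord of a face which misses the circumcenter of that face. Then $k+k'$ is nonzero and is the sum of no other pair in $\Sigma$. It therefore lies in the spectrum of $P^2$, which forces $|k+k'|^2=3$, that is, $|k-k'|=1$. Hence every face is an equilateral triangle or a square of side $1$, and $K$ is not planar.

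Projected to the unit sphere, these faces have angles $\arccos\frac13$ and $\pi-\arccos\frac13$. So exactly two of each kind meet at every vertex. Two squares cannot share an edge. Indeed, if the edge has endpoints $(\frac{\sqrt3}2,\pm\frac12,0)$, their other vertices are $(\frac1{2\sqrt3},\pm\frac12,\pm\sqrt{2/3})$, and each of these is at distance $1/\sqrt3$ from the antipode of another. Thus triangles and squares alternate at every vertex, and $K$ is a cuboctahedron.

Identify $\R^3$ with $\{\sum x_i=0\}\subset\R^4$, so that the vertices are $k_{ij}=(e_i-e_j)/\sqrt2$. Each sum of two vertices with squared length $1$ or $2$ has exactly two representations. The corresponding coefficients of $P^2$ vanish, so for distinct $i,j,l,m$,
\begin{equation}\label{cancel}
a_{ij}a_{jl}=-a_{im}a_{ml},\qquad a_{ij}a_{lm}=-a_{im}a_{lj}.
\end{equation}
Consider the related linear system
\begin{equation}\label{linear}
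v_{ij}+v_{jl}=v_{im}+v_{ml},\qquad v_{ij}+v_{lm}=v_{im}+v_{lj}.
\end{equation}
Its solutions are exactly $v_{ij}=\alpha+\beta_i-\beta_j$. To see this, treat the symmetric and antisymmetric parts of $v$ separately. For symmetric $v$, the first equations give $v_{ij}=v_{lm}$, and the second then make all entries equal. For antisymmetric $v$, the sum around every $4$-cycle vanishes. So the circulations around any two of the four oriented faces of the tetrahedron of indices add up to zero. All four therefore vanish, and $v$ is a gradient.

Applying this to $\log|a_{ij}|$ shows that the moduli are equal. By \eqref{cancel}, the circulations of $\arg a_{ij}$ around any two oriented faces add up to $\pi$ modulo $2\pi$. So they all equal $\pi/2$ or all equal $-\pi/2$. The circulations determine the phases up to a translation of $x$, and $x\mapsto-x$ exchanges the two cases. Since $g$ is one such solution, $P$ is a copy of $g$.
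\end{proof}

Odd permutations of the indices also exchange the two cases. Hence the point group of $\Gamma$ is the rotation group of the cube, which acts transitively on the twelve vectors $k_{ij}$. A $\Gamma$-invariant function has frequencies with $s\in\{0,1,2,\dots\}$, and its component with $s=1$ is a multiple of $g$.

To obtain the separation assumed in Lemma~\ref{finite} we use the following identity. If $w$ is complex valued and $\Delta w=-w$, direct differentiation gives
\begin{equation}\label{cross}
\Delta|w|^4=4\big|\nabla|w|^2\big|^2-2\operatorname{Re}\big[\bar w^2(\Delta+4)w^2\big].
\end{equation}
For a general $w$ it holds up to terms with a factor $(\Delta+1)w$ or $(\Delta+1)\bar w$.

\begin{lemma}\label{stationary}
Every translation invariant probability measure on $\ZZ$ is carried by the lamellae and the copies of $g$.
\end{lemma}

\begin{proof}
Let $\mathbb E$ be the expectation. Each $P\in\ZZ$ extends to an entire function. Put $\Phi(x,y)=P(x+y)P(x-y)$. For real $y$, the function $w=P(\cdot+iy)$ solves $\Delta w=-w$, and
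\[
|w|^2=\Phi(\cdot,iy),\qquad w^2=1+F_3(\cdot+iy)+F_4(\cdot+iy).
\]
By invariance, derivatives have mean zero, and eigenfunctions with different eigenvalues are orthogonal. So \eqref{cross} gives
\[
2\,\mathbb E|\nabla_x\Phi(x,iy)|^2=4+\mathbb E|F_3(x+iy)|^2\le Ce^{2\sqrt3|y|}.
\]
Fix $x$, an index $j$ and a bounded random variable $\phi$, and let $f(y)=\mathbb E[\phi\,\partial_{x_j}\Phi(x,y)]$. This function is bounded on $\R^3$, has compact spectrum, and satisfies $|f(iy)|\le Ce^{\sqrt3|y|}$. By the Phragm\'en--Lindel\"of and Paley--Wiener theorems, its restriction to each line through $0$ has spectrum in $[-\sqrt3,\sqrt3]$. Thus the Radon transform of $\hat f$ vanishes on the planes at distance greater than $\sqrt3$ from $0$.

Helgason's support theorem \cite[Chapter I]{helgason} states that a compactly supported distribution is supported in a closed ball if its Radon transform vanishes on the planes missing that ball. So $\hat f$ is supported in the ball of radius $\sqrt3$. It follows that, almost surely, the spectrum of $\nabla_x\Phi$ in $\R^6$ lies in the set where the $y$-frequency has length at most $\sqrt3$.

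On the other hand $\Phi$ is a tensor product, so its spectrum is $\{(k+k',k-k'):k,k'\in\Sigma\}$, where $\Sigma$ is the spectrum of $P$. The points with $k+k'\ne0$ remain in the spectrum of $\nabla_x\Phi$. For these points we get $|k-k'|\le\sqrt3$, that is, $|k+k'|\ge1$. Since $\Sigma=-\Sigma$, Lemma~\ref{finite} applies.
\end{proof}

\subsection{Rigidity of the gyroid}

Let $\mathcal K_g$ be the six-dimensional space of functions $X\cdot\nabla g$, where $X$ is an infinitesimal rigid motion. The linearization of \eqref{system} at $g$ is
\[
\mathcal Lv=\big((\Delta+1)v,\ 2(\Delta+3)(\Delta+4)(gv)\big).
\]

\begin{lemma}\label{rigid}
There are $m$ and $C$ such that, for every ball $\mathcal B$ of radius $3$ and every smooth real $v$,
\[
\operatorname{dist}_{L^2(\mathcal B)}(v,\mathcal K_g)\le C\|\mathcal Lv\|_{C^m(\mathcal B)} .
\]
\end{lemma}

\begin{proof}
Write $g=\sum_{k\in\Sigma}a_ke^{ik\cdot x}$.

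\emph{Step 1. Reduction to the kernel.} Modulo derivatives of $(\Delta+1)v$, the second component of $\mathcal Lv$ is
\[
2\sum_ka_ke^{ik\cdot x}(2k\cdot D-1)(2k\cdot D-2)v,
\]
and the operator $(D-k')^2-1$ annihilates the term with index $k'$. Apply these operators for all $k'\neq k$. We find that $\Pi_k(D)v$ is a combination of derivatives of $\mathcal Lv$, with trigonometric coefficients, where
\[
\Pi_k(\zeta)=(2k\cdot\zeta-1)(2k\cdot\zeta-2)\prod_{k'\ne k}\big(2(k-k')\cdot\zeta+|k-k'|^2\big).
\]
The zeros of $\Pi_k$ in $\mathbb C^3$ form the planes $2n\cdot\zeta=|n|^2$ with $n=k$, $n=2k$ or $n=k'-k$. No plane is common to all the $\Pi_k$: given $n$, choose $k$ not parallel to $n$ with $k\cdot n\ge0$.

The common zeros therefore lie on finitely many complexified real lines. Each of these meets the quadric $\zeta\cdot\zeta=1$ in at most two points. By the Nullstellensatz there are nonzero polynomials $\pi_j$, $j=1,2,3$, such that $\pi_j(D_j)v$ is a combination of derivatives of $\mathcal Lv$.

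Every derivative of $v$ of high order is thus a combination of lower derivatives of $v$ and derivatives of $\mathcal Lv$. By interpolation,
\[
\|v\|_{C^5(\mathcal B)}\le C\big(\|\mathcal Lv\|_{C^m(\mathcal B)}+\|v\|_{L^2(\mathcal B)}\big).
\]
By compactness and the periodicity of $g$, it now suffices to show that $\mathcal Lv=0$ on $\mathcal B$ implies $v\in\mathcal K_g$.

\emph{Step 2. The frequencies of the kernel.} If $\mathcal Lv=0$, then $\pi_j(D_j)v=0$ for each $j$. So $v$ is a finite sum of polynomials times exponentials $e^{i\zeta\cdot x}$ with $\zeta\cdot\zeta=1$. The terms with a given value of $\operatorname{Im}\zeta$ form a solution on their own, so assume that there is only one such value.

For a generic direction $e$, let $k\in\Sigma$ maximize $e\cdot k$, and let the frequency $\zeta$ of $v$ maximize $e\cdot\operatorname{Re}\zeta$. The frequency $k+\zeta$ occurs only once in $gv$. Hence $(k+\zeta)\cdot(k+\zeta)\in\{3,4\}$, that is, $k\cdot\zeta\in\{\frac12,1\}$. Every $k$ arises from some $e$, so $\operatorname{Im}\zeta=0$.

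Now take $e$ close to a given frequency $\zeta$. Every unit vector is within $45^\circ$ of $\Sigma$, so $k\cdot\zeta=\frac12$ is impossible and $\zeta=k$. Thus $v=\sum_{k\in\Sigma}a_kv_k(x)e^{ik\cdot x}$ with polynomials $v_k$.

\emph{Step 3. The polynomials.} The coefficients in $gv$ of the frequencies with $s=0,1,2$ must vanish. By \eqref{cancel}, those with $s=1,2$ give \eqref{linear}, so $v_k=\alpha(x)+ik\cdot X(x)$. The one with $s=0$ gives $\alpha=0$.

The equation $(\Delta+1)v=0$ gives $2ik\cdot\nabla v_k+\Delta v_k=0$, and the frequency $2k$ in $gv$ gives $4ik\cdot\nabla v_k+\Delta v_k=0$. Hence $k\cdot(\nabla X)k=0$ for all $k\in\Sigma$. The matrices $k\otimes k$ span the symmetric matrices, so $X$ is an infinitesimal rigid motion.
\end{proof}

\begin{corollary}\label{isolated}
The set $\ZZ'$ of elements of $\ZZ$ which are not copies of $g$ is compact. Its invariant probability measures are carried by the lamellae.
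\end{corollary}

\begin{proof}
Suppose that $P\in\ZZ$ is close to a copy of $g$ in $L^2(\mathcal B)$. We may assume that $g$ is the closest copy. Then $v=P-g$ is orthogonal to $\mathcal K_g$, and $\mathcal Lv$ is quadratic in $v$. Lemma~\ref{rigid} and interpolation with the uniform bounds on $\ZZ$ give
\[
\|v\|_{L^2(\mathcal B)}\le C\|v\|^2_{C^{m+4}(\mathcal B)}\le C\|v\|_{L^2(\mathcal B)}^{3/2}.
\]
So $v=0$ on $\mathcal B$, and everywhere by analyticity. Hence $\ZZ'$ is closed. The last claim follows from Lemma~\ref{stationary}.
\end{proof}

\section{The nonlocal problem near onset}

\subsection{Rescaling}

Let $z=(p,q)$ and $\gamma_\delta=36/\rho-\delta$. Expand $W$ about $M^*$, drop a constant, and divide by $\frac29\nu^2$. At the parameters $(M^*,\gamma^{\delta,h})$ the energy becomes
\begin{equation}\label{normal}
\tfrac12\Big\langle p,\Big(s-2+\frac{1-h}s\Big)p\Big\rangle+\tfrac12\Big\langle q,\Big(s+a+\frac{\gamma_\delta}s\Big)q\Big\rangle+\int_\TT V(z),
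\end{equation}
where
\[
V=bqp^2+b'q^3+|z|^4,\qquad b'=(2t-\tfrac83)/\sqrt\nu .
\]
For the other parameters in Theorem~\ref{main} there are additional quadratic and cubic terms with coefficients $O(h^{3/2})$. The following inequality rules out competitors of large amplitude:
\begin{equation}\label{coercive}
2.2\,q^2+z\cdot\nabla V(z)\ge c\,(q^2+|z|^4).
\end{equation}
For $q\ge0$ it follows from $b>0$ and $|b'|<1$. For $q\le0$ the left side equals
\[
4\big(|z|^2+\tfrac38bq\big)^2+\big(2.2-\tfrac9{16}b^2\big)q^2+3(b'-b)q^3,
\]
and we have $b^2<3.87$ and $b'<b$. Integrating along rays gives the same lower bound for $1.1q^2+V$.

Fix a smooth nonincreasing function $\omega$ on $[0,\infty)$ with $\omega(s)\le1/s$ and equality for $s\ge\frac1{10}$. Replace $1/s$ by $\omega(s)$ in all the Coulomb terms. Since $\gamma$ is positive definite, this does not increase the energy. It changes nothing for states with no frequencies in $s<\frac1{10}$.

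We can write $s-2+\omega=(1-s)^2\ell(s)^2$ with $\ell$ smooth and positive. For small $\delta$,
\[
L_\delta(s):=s+a+\gamma_\delta\,\omega(s)\ge2.2,
\]
because $\rho-10+12/\sqrt\rho>2.24$. The effective quartic weight is
\[
\MM_\delta=1-\frac{b^2}{2L_\delta}.
\]
Set $\lambda=1/(\rho-\frac43)$ and $\NN=\MM_0-\lambda(s-\frac43)$. Condition \eqref{tuning} gives the factorization on which the proof rests:
\begin{equation}\label{factor}
\NN(s)=\frac{\lambda(4-s)(s-3)^2}{sL_0(s)}\qquad(s\ge\tfrac1{10}).
\end{equation}
Also $\NN>0$ on $[0,\frac1{10}]$, where $L_0>40$. Put
\[
\mu_\delta=2+\tfrac43\MM_\delta(3)+\tfrac16\MM_\delta(4),\qquad h=2\mu_\delta\eta^2,\qquad p=\eta P,\qquad q=\eta^2Q,\qquad U=(P,Q).
\]
Note that $\mu_0=2+\frac83\lambda$.

From now on $\delta$ is small, and $\eta$ is small depending on $\delta$. The constants $c,C$ are independent of $\delta$, $\eta$ and $\TT$. The symbol $o(1)$ refers to $\eta\to0$ with $\delta$ fixed, uniformly in $\TT$ and in the admitted parameters.

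Divide the modified energy by $\eta^4$, and add linear terms which vanish on admissible states. With $r=\ell(s)(\Delta+1)P$, we obtain
\begin{equation}\label{E}
E(U)=\frac{\|r\|^2}{2\eta^2}+\frac12\langle Q,L_\delta Q\rangle-\mu_\delta\langle P,\omega P\rangle+\int_\TT\big[bQ(P^2-1)+P^4+\qq\big].
\end{equation}
Here $\qq$ is the sum of
\[
\eta^2(b'Q^3+2P^2Q^2+\eta^2Q^4),
\]
the terms due to the perturbation of the parameters, and $m_1P+m_2Q$. The perturbation terms have coefficients $O(\eta)$, and the constants $m_1,m_2$ are chosen in the next lemma. We consider $E$ \emph{without} any constraint on the means.

\begin{lemma}\label{crystal}
There are $\kappa=1+o(1)$, constants $m_1,m_2=o(1)$, and a smooth critical point $U_*=(P_*,Q_*)$ of $E$ with mean zero, such that $U_*(x/\kappa)$ is $\Gamma$-invariant and converges in $C^\infty$ to
\[
\big(g,\ -bL_\delta^{-1}(g^2-1)\big).
\]
Its energy per unit volume, which we call $e_0$, is stationary under dilations of $U_*$.
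\end{lemma}

\begin{proof}
Minimize the energy per unit volume over $\kappa\in[0.9,1.1]$ and over all $U$ of mean zero for which $U(x/\kappa)$ is $\Gamma$-invariant. By \eqref{coercive} a minimizer exists, and over a period cell $r/\eta$ is bounded in $L^2$, $P$ in $L^4$, and $Q$ in $H^1$.

Along a subsequence, therefore, $P(x/\kappa)\to Ag$ in $H^1$ for some $A\in\R$, and $A=0$ unless $\kappa\to1$. Minimizing over $Q$ and using \eqref{gsquare}, we see that the limit of the energy density is at least $\frac12\mu_\delta A^4-\mu_\delta A^2$. The pair in the statement has limiting energy density $-\frac12\mu_\delta$. Hence $\kappa\to1$, $A=\pm1$, and $Q$ converges as claimed. If $A=-1$, replace $U(x)$ by $U(-x)$.

By symmetry, the Euler--Lagrange equations hold up to additive constants, and elliptic regularity gives smooth convergence. These constants tend to zero, because $\av g^2=1$ and $g$ is odd. We choose $m_1,m_2$ to cancel them.
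\end{proof}

Let $u_*$ be the state corresponding to $U_*$. It satisfies Theorem~\ref{main}(a). It has no frequencies in $s<\frac1{10}$, so its energy is unaffected by the modification.

\begin{remark}\label{shape}\rm
On $\{g=0\}$ we have $F_3+F_4=-1$, and $|F_4|\le1$ by \eqref{gsquare}. At a critical point in this set we would also have $3F_3+4F_4=0$, and so $F_4=3$. Hence $0$ is a regular value of $g$, and $\{p_*=0\}$ is a small smooth deformation of $\{g=0\}$. Since $L_\delta(3)<L_\delta(4)$, the limit $-bF_3/L_\delta(3)-bF_4/L_\delta(4)$ of $Q_*$ is at least $b/L_\delta(4)>0$ on $\{g=0\}$.
\end{remark}

\begin{lemma}\label{sup}
On every torus $E$ has a minimizer. Every minimizer is smooth and satisfies
\[
\eta|P|+\eta^2|Q|\le C\eta^{1/4}.
\]
\end{lemma}

\begin{proof}
Existence follows from \eqref{coercive}. Lift the minimizer to $\R^3$ and return to the variables $z$. Test the Euler--Lagrange equations with $\phi^2z$, where $\phi=(1+\eta^2|x-x_0|^2)^{-1}$.

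The kernel of $\omega$ is even, integrable and rapidly decaying. So commuting $\phi$ through the quadratic forms costs at most $C\eta^2\int\phi^2|z|^2$. Using $s-2+\omega\ge0$, $L_\delta\ge2.2$ and \eqref{coercive}, we get
\[
c\int\phi^2(q^2+|z|^4)\le C\int\phi^2\big(\eta^2|z|^2+\eta^2|q|+\eta^3|p|\big).
\]
Young's inequality gives $\int\phi^2|z|^4\le C\eta^4\int\phi^2\le C\eta$ for every $x_0$. The equations are elliptic with cubic nonlinearity, and local regularity estimates give $|z|\le C\eta^{1/4}$.
\end{proof}

\subsection{Expanding the energy in squares}

By a \emph{local expression} we mean a finite sum of terms
\[
\int U_{i_1}(x+y_1)\cdots U_{i_j}(x+y_j)\,dK(y),
\]
where the $K$ are finite measures with finite moments of all orders. Its \emph{size} is the sum of the numbers $\int(1+|y|)^{100}d|K|$. All the expressions below commute with isometries.

Let $P^\flat=\theta(D)P$, where $\theta$ is smooth and radial, equals $1$ near the unit sphere, and is supported where $||k|-1|<\frac1{100}$. Both $P-P^\flat$ and $(\Delta+1)P^\flat$ are convolutions of $r$ with integrable, rapidly decaying kernels. Write $F=(P^\flat)^2-1$, and let
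\[
\pp_1[P^\flat]=\partial_\delta\big|_{\delta=0}\big(F\MM_\delta F-\mu_\delta(P^\flat)^2\big).
\]
We have $\partial_\delta\MM_\delta|_{\delta=0}=-b^2s/(2(sL_0)^2)$ at $s=3,4$. Let $d_j=jL_0(j)$, so that $0<d_3<d_4$. By \eqref{gsquare},
\begin{equation}\label{gap}
\av\pp_1[\text{lamella}]-\av\pp_1[g]=\frac{b^2}2\Big(\frac2{d_3^2}+\frac1{3d_4^2}-\frac2{d_4^2}\Big)=:4c_*>0 .
\end{equation}

\begin{proposition}\label{squares}
There is $c_1>0$ such that, for each small $\delta$,
\[
E(U)=\int_\TT\big(|R[U]|^2+\pp[U]-\tfrac12\mu_0\big),\qquad R=(R_1,R_2,R_3,R_4),
\]
where
\begin{gather*}
R_1=\frac{r+\eta^2\Lambda}{\sqrt2\,\eta},\qquad R_2=\frac{L_\delta^{1/2}Q+bL_\delta^{-1/2}(P^2-1)}{\sqrt2},\qquad R_3=\sqrt{c_1}\,B[P^\flat],\\
\pp=\delta\,\pp_1+\pp_2-\tfrac12\eta^2\Lambda^2+\qq .
\end{gather*}
Here $\Lambda$, $R_4$ and $\pp_2$ are local expressions depending on $\delta$ but not on $\eta$, with the following properties:
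\begin{itemize}
\item $\Lambda$ has degree $3$ in $P$;
\item $R_4$ has degree $2$ in $P^\flat$, takes values in a Hilbert space, and vanishes at $g$;
\item $\pp_2$ has degree $4$ in $P^\flat$ and size $O(\delta^2)$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\simeq$ for equality up to a term $\langle\Lambda,r\rangle$, with $\Lambda$ a local expression of degree at most $3$ in $P$. At the end, the sum of these terms is combined with $\|r\|^2/2\eta^2$ to give $\|R_1\|^2-\frac12\eta^2\|\Lambda\|^2$.

\emph{Step 1. The sum rule.} Complete the square in $Q$. In the remaining terms, replace $P$ by $P^\flat$ and $\omega P^\flat$ by $P^\flat$. This gives
\[
E\simeq\frac{\|r\|^2}{2\eta^2}+\|R_2\|^2+\int\qq+\langle F,\MM_\delta F\rangle+\int\big[(2-\mu_\delta)(P^\flat)^2-1\big].
\]
For any smooth $f$, integration by parts gives
\[
\langle f^2,(s-\tfrac43)f^2\rangle=-\tfrac43\int f^3(\Delta+1)f .
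\]
Apply this with $f=P^\flat$. The last two terms in $E$ are then
\[
\simeq\langle F,\NN F\rangle+\int\big(\delta\,\pp_1-\tfrac12\mu_0\big),
\]
up to an expression of size $O(\delta^2)$, which we put into $\pp_2$.

\emph{Step 2. The simple zero.} The weight $\NN$ changes sign at $s=4$, so it is not the square of a smooth multiplier. We remove this zero by means of \eqref{cross}.

Let $\vartheta$ be a smooth cutoff on $\R$, equal to $0$ below $0.9$ and to $1$ above $0.95$. For $e\in S^2$ and large $\tau$ put
\[
w_e=\vartheta(e\cdot D)\exp(\tau e\cdot D)P^\flat,\qquad \Psi(s)=\frac{\sinh(2\tau\sqrt s)}{2\tau\sqrt s},\qquad n=-\NN'(4)>0 .
\]
Let $R_4'=(2n/\Psi(4))^{1/2}\,\nabla|w_e|^2$, regarded as an element of $L^2(S^2)$ with the normalized measure $de$. When $P^\flat=g$, each $w_e$ contains at most one frequency, and so $R_4'=0$. By \eqref{cross},
\[
\|R_4'\|^2\simeq\frac n{\Psi(4)}\int_{S^2}\langle w_e^2,(4-s)w_e^2\rangle\,de .
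\]
As a quartic form in $P^\flat$, the right side has the symbol
\[
\frac{n(4-s)}{\Psi(4)}\int_{S^2}\prod_{i=1}^4\vartheta(e\cdot k_i)\exp(\tau e\cdot k_i)\,de,
\]
where $k_1+k_2=k_3+k_4$ and $s=|k_1+k_2|^2$. Without the cutoffs the integral equals $\Psi(s)$.

The cutoffs matter only where $\sum_ie\cdot k_i\le3.98$, whereas $\Psi(4)\sim\exp(4\tau)/8\tau$. Removing them therefore changes the symbol by an amount which tends to zero, with all its derivatives, as $\tau\to\infty$. The same is true if we then multiply by a cutoff $\vartheta_1(s)$ equal to $0$ below $3.4$ and to $1$ above $3.6$. Thus, for $\tau$ large depending on $\delta$,
\[
\|R_4'\|^2\simeq\langle F,n(4-s)\psi F\rangle,\qquad \psi=\vartheta_1\Psi/\Psi(4),
\]
up to an expression of size $\delta^2$, which we put into $\pp_2$.

\emph{Step 3. The remaining weight.} On $[3.4,4]$ we have
\[
\psi\le\exp(-\tau(4-s)/4),\qquad \frac{\NN}{n(4-s)}\ge\exp(-C(4-s)),
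\]
and both left sides equal $1$ at $s=4$. With \eqref{factor}, this shows that
\[
\NN-n(4-s)\psi=(4-s)^2(s-3)^2(c_1+H)\qquad\text{on }[0,4],
\]
where $H$ is smooth and positive and $c_1>0$ is independent of large $\tau$. Extend $H$ to a smooth positive function on $[0,5]$, an interval which contains all values of $s$ in the spectrum of $F$.

The two sides of the last identity now differ by a smooth function of $s=|k_1+k_2|^2$ which vanishes when $|k_1|=|k_2|=1$. By Taylor's formula in $|k_1|$ and $|k_2|$, the corresponding quartic form is $\simeq0$. We take $R_4=\big(R_4',\,(4-s)(s-3)\sqrt H\,F\big)$.
\end{proof}

\begin{lemma}\label{residual}
In every $C^j$ norm, $R[U_*]=o(1)$ and $R_1[U_*]/\eta=O(\delta)$. Moreover,
\[
e_0=-\tfrac12\mu_0+\delta\av\pp_1[g]+O(\delta^2).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{crystal}, $R_2$, $R_3$ and $R_4$ tend to zero at $U_*$. Put $\Xi=\sqrt2R_1[U_*]/\eta$. The first variation of $\int\pp$ at $U_*$ is $O(\delta)$, so the Euler--Lagrange equation for $P$ reads
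\[
\ell(s)(\Delta+1)\Xi=O(\delta)+o(1)\|\Xi\|_\infty .
\]
This bounds every component of the symmetric function $\Xi$ except the one along $g(\kappa x)$.

Under a dilation of $U_*$, the derivative of $r$ in rescaled coordinates is $-2\ell(1)g+o(1)$. Stationarity under dilations therefore bounds the remaining component in the same way. Hence $\Xi=O(\delta)$, and the other claims follow.
\end{proof}

\section{Global minimality}

Let $U$ be a minimizer of $E$ on $\TT$, lifted to $\R^3$. Our aim is to show that $E(U)\ge e_0|\TT|$, with equality only for copies of $U_*$. It is enough to prove this on a finite cover of $\TT$, so we assume that $\TT$ has no short closed geodesics.

We average with a radial weight $\chi$ such that
\[
\int\chi=1,\qquad \operatorname{supp}\hat\chi\subset\{|k|<\tfrac12\},\qquad \chi\asymp(1+|x|)^{-20},\qquad |\nabla^j\chi|\le C_j\chi .
\]
To construct one, convolve $(1+|x|^2)^{-10}$ with a nonnegative radial Schwartz function of compact spectrum, and dilate. By Corollary~\ref{isolated} and \eqref{gap}, we can take the dilation so large that
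\begin{equation}\label{average}
\chi*\pp_1[P]\ge\av\pp_1[g]+3c_*\qquad\text{for all }P\in\ZZ' .
\end{equation}
Indeed, averages of the translates of elements of $\ZZ'$ over larger and larger scales accumulate only at invariant measures. We now fix $\chi$.

Define the averaged energy density
\[
\bar e=\chi*\big(|R[U]|^2+\pp[U]\big)-\tfrac12\mu_0 ,\qquad\text{so that}\qquad\int_\TT\bar e=E(U).
\]
Convolution with $\chi$ replaces any function with the periods of $U_*$ by its mean. So $\bar e\equiv e_0$ when $U$ is a copy of $U_*$.

\subsection{Comparison with copies of the gyroid}

Fix a point $x$, and let $\|f\|_\chi^2=\int\chi(x-y)|f(y)|^2dy$. Convolutions with rapidly decaying kernels are bounded in this norm. For a function of compact spectrum, the norm controls all derivatives near $x$.

Given a copy $U'$ of $U_*$, write $v=U-U'=(v_P,v_Q)$ and $v^\flat=\theta(D)v_P$. Put
\[
S=\|R[U]-R[U']\|_\chi^2,\qquad \DD^2=\|v\|_\chi^2+\|v_P^2\|_\chi^2,\qquad \DD_0^2=\|\min(|v^\flat|,1)\|_\chi^2 .
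\]

\begin{lemma}\label{control}
For every $x$ and every copy $U'$,
\begin{gather}
\|(\Delta+1)v^\flat\|_\chi\le C\eta(\sqrt S+\DD),\label{c1}\\
\big\|(v^\flat)^2\mathbf 1_{\{|v^\flat|>10\}}\big\|_\chi\le C\sqrt S+o(1)\DD,\label{c2}\\
\DD^2\le C(S+\DD_0^2).\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
Lemma~\ref{sup} gives $\eta|v_P|=o(1)$. Hence $\eta^2\|\Lambda[P]-\Lambda[P']\|_\chi=o(\eta)\DD$, and the component $R_1$ yields
\[
\|\ell(s)(\Delta+1)v_P\|_\chi\le C\eta\sqrt S+o(\eta)\DD .
\]
The same bound follows for $v_P-v^\flat$ and for the derivatives of $(\Delta+1)v^\flat$. This proves \eqref{c1}. Using Lemma~\ref{sup} again, we also get $\|(v_P-v^\flat)^2\|_\chi\le o(1)(\sqrt S+\DD)$.

For a general function, \eqref{Bpos} holds up to products of derivatives of $P$ with derivatives of $(\Delta+1)P$, each of order at most two. The derivatives of $P^\flat$ are $o(1/\eta)$, and those of $(\Delta+1)P'^\flat$ are $O(\eta)$. Therefore
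\[
2(P^\flat)^2\le\big|B[P^\flat]-B[P'^\flat]\big|+13+o(1/\eta)\sum_{j\le2}|\nabla^j(\Delta+1)v^\flat| .
\]
Since $|P'^\flat|\le2$, the component $R_3$ gives \eqref{c2}.

Finally, $R_2$ gives $\|v_Q\|_\chi\le C(\sqrt S+\|v_P\|_\chi+\|v_P^2\|_\chi)$. Adding these estimates and absorbing $o(1)\DD$ proves \eqref{c3}.
\end{proof}

Choose a maximal $\frac12$-separated set $\{x_\alpha\}$ in $\TT$. Take a partition of unity $\zeta_\alpha$ subordinate to the balls $B(x_\alpha,1)$, with $|\nabla\zeta_\alpha|\le C$ and $\int\zeta_\alpha\ge c$. The norms $\|\cdot\|_\chi$ centered at points within a bounded distance of each other are uniformly equivalent.

Let $\sigma,c_0>0$ be small, and let $m$ be as in Lemma~\ref{rigid}. We call $\alpha$ \emph{bad} if $\|R[U]\|_\chi^2>c_0$ at $x_\alpha$.

\begin{lemma}\label{types}
There is $\sigma_1>0$ such that, for each $\sigma$ and for $c_0$ small depending only on $\sigma$, every $\alpha$ which is not bad is of one of the following types.
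\begin{enumerate}
\item[(G)] $P^\flat$ is within $\sigma$ of a copy of $g$ in $C^{m+4}(B(x_\alpha,10))$.
\item[(L)] $P^\flat$ is at distance at least $\sigma_1$ from every copy of $g$ in $L^2(B(x_\alpha,3))$, and
\[
\chi*\pp_1[P^\flat]\ge\av\pp_1[g]+2c_*\quad\text{on }B(x_\alpha,1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples, centered at the origin, along which $\|R[U]\|_\chi$, $\eta$ and all the $o(1)$ terms tend to zero. By Lemma~\ref{residual}, $S\to0$ for any choice of $U'$. By \eqref{c3}, $\DD$ is bounded.

A subsequence of $P^\flat$ therefore converges in $C^\infty_{\rm loc}$. The limit belongs to $\ZZ$, by \eqref{c1} and the component $R_3$. By \eqref{c2}, the convergence also holds in $L^4(\chi\,dy)$, so $\chi*\pp_1$ passes to the limit.

If the limit is a copy of $g$, we obtain (G). If it lies in $\ZZ'$, we obtain (L) from Corollary~\ref{isolated} and \eqref{average}.
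\end{proof}

For small $\sigma$, points of types (G) and (L) cannot be within distance $2$ of each other. Let $N_{\rm bad}$ and $N_L$ be the numbers of bad indices and of indices of type (L).

For $\alpha$ of type (G), let $U_\alpha$ be a copy of $U_*$ which minimizes
\[
d_\alpha=\|P^\flat-P_\alpha^\flat\|_{L^2(B(x_\alpha,3))}.
\]
We attach the subscript $\alpha$ to $S$, $\DD$ and $\DD_0$ when $x=x_\alpha$ and $U'=U_\alpha$.

The copies of $U_*$ form a compact manifold, which is embedded by restricting $P'^\flat$ to any unit ball. So two copies whose restrictions are at distance $d$ differ by an isometry which moves points at distance $\varrho$ from the ball by at most $C(1+\varrho)d$.

\begin{lemma}\label{korn}
If $\sigma$ is small enough, then
\[
\sum_{(G)}\DD_\alpha^2\le C\sum_{(G)}S_\alpha+CN_{\rm bad}.
\]
\end{lemma}

\begin{proof}
Let $\alpha$ be of type (G), and let $\mathcal B=B(x_\alpha,3)$. On $\mathcal B$, the function $P_\alpha^\flat$ is $o(1)$-close to a copy $g'$ of $g$. Also $v^\flat$ is orthogonal to the tangent space of the manifold of copies, which is $o(1)$-close to $\mathcal K_{g'}$. We have
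\[
B[P^\flat]-B[P^\flat_\alpha]=(\Delta+3)(\Delta+4)\big(2P_\alpha^\flat v^\flat+(v^\flat)^2\big),
\]
and $\|v^\flat\|_{C^{m+4}(\mathcal B)}\le C\min(\sigma,\DD_\alpha)$. Lemma~\ref{rigid}, \eqref{c1} and the component $R_3$ give
\begin{equation}\label{local}
d_\alpha^2\le CS_\alpha+C\sigma^2\DD_\alpha^2 .
\end{equation}

Extend the definition of $d_\beta$ by setting it equal to $1$ for bad $\beta$ and to $0$ for $\beta$ of type (L). Join $x_\alpha$ to a net point $x_\beta$ at distance $\varrho$ by a chain of $O(1+\varrho)$ net points along the segment, with steps of length at most $2$. We claim that
\[
\int_{B(x_\beta,1)}\min(|P^\flat-P^\flat_\alpha|,1)^2\le C(1+\varrho)^3\sum_{\beta'\in\text{chain}}d_{\beta'}^2 .
\]
If the whole chain is of type (G), this follows by comparing consecutive copies. If not, the chain contains a bad point and the bound is trivial.

Multiply by $(1+\varrho)^{-20}$ and sum over $\alpha$ and $\beta$. We obtain
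\[
\sum_{(G)}\DD_{0,\alpha}^2\le C\sum_{(G)}d_\alpha^2+CN_{\rm bad}.
\]
Combining this with \eqref{c3} and \eqref{local} proves the lemma, once $\sigma$ is small.
\end{proof}

We now fix $\sigma$, and then $c_0$. Neither depends on $\delta$.

\subsection{The first order terms}

The remainder $\pp$ is small, but it has a part which is linear in the deviation $v$, and the squares cannot absorb this part. The next lemma shows that it is a divergence. The corresponding flux is independent, to first order, of the copy used for comparison.

\begin{lemma}\label{flux}
For each $\alpha$ of type \textup{(G)} there is a vector field $Y_\alpha$ such that, on $B(x_\alpha,1)$,
\begin{equation}\label{expand}
\bar e-e_0\ge cS_\alpha+\dv Y_\alpha-C\delta\DD_\alpha^2,\qquad |Y_\alpha|\le C\delta\DD_\alpha .
\end{equation}
If $\beta$ is also of type \textup{(G)}, then on $B(x_\alpha,1)\cap B(x_\beta,1)$,
\begin{equation}\label{match}
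|Y_\alpha-Y_\beta|\le C\delta(\DD_\alpha^2+\DD_\beta^2).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. Expansion.} Take $U_\alpha=U_*$, the other copies being treated by composing with an isometry. Write
\[
|R[U]|^2+\pp[U]=|R[U]-R[U_*]|^2+\Big(2R[U_*]\cdot R[U]-|R[U_*]|^2+\pp[U]\Big).
\]
Convolve the last bracket with $\chi$, and expand it in $v=U-U_*$. We have
\[
2R_1[U_*]R_1[U]=\Xi\,(r+\eta^2\Lambda),
\]
where $\Xi=O(\delta)$, and the other components of $R[U_*]$ are $o(1)$ by Lemma~\ref{residual}. The differential operators in $r$ and $R_2$ act linearly, and we move them onto the smooth factors. So the linear part is
\[
I_x(v)=\int K(x,y)\cdot v(y)\,dy,
\]
where $K$ and its derivatives are bounded by $C\delta\chi(x-y)$.

By Lemma~\ref{sup}, each term of higher order in $v$ is bounded through H\"older's inequality by $C\delta\DD^2$. For example, $\eta^2v_P^6\le o(1)v_P^4$ and $\eta^2|v_Q|^3\le o(1)v_Q^2$. Thus
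\[
\bar e(x)-e_0\ge cS_\alpha+I_x(v)-C\delta\DD_\alpha^2,
\]
and $I_x$ is the first variation of $\bar e(x)$ at $U_*$.

\emph{Step 2. The flux.} We have $K(x,y)=\int\chi(x-x')K_0(x',y)\,dx'$, where $K_0$ is the corresponding distributional kernel before averaging. Since $U_*$ is critical, $\int K_0(x',y)\,dx'=0$. So we may replace $\chi(x-x')$ in this formula by
\[
\chi(x-x')-\chi(x-y)=\dv_x\int_0^1(y-x')\,\chi\big(x-y-\varsigma(x'-y)\big)\,d\varsigma .
\]
This gives $I_x(v)=\dv J_x(v)$. The kernel of $J$ obeys the same bounds as $K$ and has spectrum in $\{|k|<\frac12\}$ in the variable $x$. Moreover, $J$ is equivariant under the symmetries of $U_*$.

Let $X$ be an affine vector field. Then
\[
J_x(X\cdot\nabla U_*)=A\,X(x)+A'\,\nabla X,
\]
where the tensors $A,A'$ are periodic in $x$. They have spectrum in $\{|k|<\frac12\}$, so they are constant. They are also invariant under the rotation group of the cube. The only invariant tensors of ranks two and three are the multiples of the identity and of the alternating tensor. Hence
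\[
J_x(X\cdot\nabla U_*)=a_1X(x)+a_2\curl X,\qquad a_1,a_2=O(\delta).
\]
For $X(x)=x$, the quantity $3a_1=I_x(x\cdot\nabla U_*)$ is the derivative of the energy per unit volume under dilation. It vanishes by Lemma~\ref{crystal}, so $a_1=0$.

To remove $a_2$, put
\[
Z_x(v)=\frac3{\av|\nabla P_*|^2}\int\chi(x-y)\,v_P(y)\nabla P_*(y)\,dy .
\]
Then $Z_x(X\cdot\nabla U_*)=X(x)$. Let $\tilde J=J-a_2\curl Z$. It has divergence $I$, obeys the same bounds as $J$, and annihilates $X\cdot\nabla U_*$ for every affine $X$.

For a copy $U_\alpha$, transport $\tilde J$ by the isometry and call the result $\tilde J^\alpha$. This is well defined by equivariance. The field $Y_\alpha=\tilde J^\alpha(U-U_\alpha)$ satisfies \eqref{expand}.

\emph{Step 3. Changing the copy.} For overlapping balls, $U_\alpha$ and $U_\beta$ differ by a rigid motion of size $d\le C(\DD_\alpha+\DD_\beta)$. We have
\[
Y_\alpha-Y_\beta=(\tilde J^\alpha-\tilde J^\beta)(U-U_\beta)+\tilde J^\alpha(U_\beta-U_\alpha).
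\]
The first term is $O(\delta d\,\DD_\beta)$. For the second, there is an affine $X$ with
\[
U_\beta-U_\alpha=X\cdot\nabla U_\alpha+O\big(d^2(1+|y-x_\alpha|)^2\big).
\]
So the second term is $O(\delta d^2)$, and \eqref{match} follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (a) was proved in Lemma~\ref{crystal}. For (b), write
\[
E(U)-e_0|\TT|=\sum_\alpha\int\zeta_\alpha(\bar e-e_0).
\]
At any point, \eqref{c3} with an arbitrary copy $U'$ gives $\DD^2\le C(1+\|R[U]\|_\chi^2)$. Hence, by Lemma~\ref{sup} and Proposition~\ref{squares},
\[
|\chi*\pp_1|\le C(1+\|R[U]\|_\chi^2),\qquad |\chi*(\pp-\delta\pp_1)|\le C\delta^2(1+\|R[U]\|_\chi^2).
\]
We use the value of $e_0$ from Lemma~\ref{residual}, and consider the three kinds of index.

If $\alpha$ is bad, then for small $\delta$ we have on $B(x_\alpha,1)$
\[
\bar e-e_0\ge\|R[U]\|_\chi^2-C\delta(1+\|R[U]\|_\chi^2)\ge c .
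\]

If $\alpha$ is of type (L), then on $B(x_\alpha,1)$
\[
\bar e-e_0\ge2c_*\delta-C\delta^2\ge c_*\delta .
\]

If $\alpha$ is of type (G), we use \eqref{expand}. The divergence terms add up to
\[
-\int_\TT\sum_{(G)}\nabla\zeta_\alpha\cdot Y_\alpha .
\]
At a point covered only by balls of type (G), we have $\sum_{(G)}\nabla\zeta_\alpha=0$, and \eqref{match} applies. At any other point of a ball of type (G), one of the covering balls is bad, and we use $|Y_\alpha|\le C\delta(1+\DD_\alpha^2)$. So the divergence terms contribute at least $-C\delta\big(\sum_{(G)}\DD_\alpha^2+N_{\rm bad}\big)$.

Altogether,
\[
E(U)-e_0|\TT|\ge c\sum_{(G)}S_\alpha+cN_{\rm bad}+c\delta N_L-C\delta\Big(\sum_{(G)}\DD_\alpha^2+N_{\rm bad}\Big).
\]
By Lemma~\ref{korn}, for small $\delta$ this gives
\[
E(U)-e_0|\TT|\ge c\Big(\sum_{(G)}\DD_\alpha^2+N_{\rm bad}+\delta N_L\Big)\ge0 .
\]
If equality holds, every index is of type (G) and $\DD_\alpha=0$. Since $\chi>0$, this means that $U=U_\alpha$.

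Thus $\min E\ge e_0|\TT|$, and only copies of $U_*$ can attain the value $e_0|\TT|$. On admissible states, the normalized energy $\mathcal E$ is at least $E$, and the two agree on copies of $u_*$. This proves (b).
\end{proof}

\end{document}
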